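# Asymptotic enumeration of maps, uniformly in the genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$ we determine the number of $d$-valent maps of genus $g$ up to a factor $1+o(1)$ as $g\to\infty$, uniformly in the number of vertices. The formula is explicit, including its constant, and holds more generally for nonnegative weights on any finite set of degrees at least 3. In particular we obtain the asymptotic number of triangulations whose genus is proportional to their size. We also prove the leading large-genus law predicted by Mariño, Schiappa and Weiss for the corresponding matrix models.

## 1. Introduction

A map is a connected graph, with loops and multiple edges allowed, cellularly embedded in a closed oriented surface. How many $d$-valent maps of genus $g$ have $j$ vertices?

### 1.1 Previous results

For **fixed genus** much is known. Ercolani, Lega and Tippings [ELT] express the counts for even $d$ through $3g-2$ coefficients, which must be computed separately for each genus. They give the result for $d=4$ and $g\le7$. Gharakhloo and Latimer [GL] treat all even $d$ for $g\le4$, and further structure is found in [GXYZ]. Fixed-genus asymptotics go back to Bender and Canfield [BC]; see also [Er, BGH].

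For **growing genus** the best results are the following.

- Budzinski and Louf count triangulations [BL1] and bipartite maps [BL2] of size $n$ and genus $g\sim\theta n$, up to a factor $e^{o(n)}$. Ratios of consecutive counts are studied in [BL1, Lo].
- Gao [Ga] counts cubic maps, up to a constant factor, when the number of faces divided by $\log n$ stays in a compact subset of $(0,2)$.
- Sharp asymptotics in all regimes are known for one-face maps with unrestricted degrees, which satisfy a linear recurrence [ACCR, EFLW].

An asymptotic equivalent for triangulations with $g\sim\theta n$ is the subject of Conjecture 27 of Elvey Price, Fang, Louf and Wallner [EFLW], who identify the nonlinearity of the recurrence as the obstacle. (An earlier conference paper [GK] states a formula of the shape $(g!)^2\alpha(\theta)\beta(\theta)^n\gamma(\theta)^{2g}$. The formula proved here has an additional factor $g^{-7/2}$.) For $d\ge5$, to my knowledge, even the exponential order was unknown.

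### 1.2 New results

Fix weights $q_3,\dots,q_D\ge0$, not all zero, and put
$$V(z)=\frac{z^2}2-\sum_k q_k\frac{z^k}{k},\qquad Q(z)=z-V'(z),\qquad \Delta=\gcd\{k-2:q_k>0\}.$$
Let $\kappa=2$ if $\Delta$ is even and $\kappa=1$ otherwise. Define
$$F(g,f)=\sum_{\mathfrak m}\frac1{|\mathrm{Aut}\,\mathfrak m|}\prod_{v}q_{\deg v},$$
where the sum is over maps of genus $g$ with $f$ faces and all degrees in $[3,D]$. Put $\chi=2g-2+f$. By Euler's formula, $F(g,f)=0$ unless $\Delta\mid2\chi$.

For a polynomial $P$, define $P_k$ by $P\big(s+\sqrt r(z+z^{-1})\big)=\sum_kP_kz^k$. Let $r(x),s(x)$ be the power series without constant term that solve the classical planar equations
$$r=x+\sqrt r\,Q_1,\qquad s=Q_0,\tag{1}$$
and let $x_c$ be the radius of convergence of $r$. Set
$$\mu(x,p)=\frac1{\sqrt r}\sum_{k\ge1}Q_k\frac{\sinh(kp/2)}{\sinh(p/2)}.$$
For $0<x<x_c$ let $p=p(x)$ be the positive solution of $\mu(x,p)=1$, and put
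$$A(x)=\int_x^{x_c}p(y)\,dy,\qquad b(x)=\big(\partial_p\mu(x,p(x))\big)^{-1/2}.$$
Lemma 5 evaluates $A$ in closed form. Given $f,g\ge1$, define $x\in(0,x_c)$ and $\sigma>0$ by
$$f=2g\,\frac{xp}{A},\qquad \sigma^2=2g\,x\frac{d}{dx}\Big(\frac{xp}A\Big).\tag{2}$$
Finally, let $\Gamma^*(y)=\Gamma(y)/(\sqrt{2\pi}\,y^{y-1/2}e^{-y})$.

**Theorem 1.** *As $g\to\infty$, uniformly over all $f\ge1$ with $\Delta\mid2\chi$,*
$$\boxed{F(g,f)\sim\frac{\Delta}{2\pi^{3/2}}\cdot\frac{b}{4\sqrt r\,\sinh^2(p/2)}\cdot\frac{\Gamma(2g-\frac52)}{A^{2g-5/2}\,x^{f}\,\sqrt{2\pi\sigma^2}}\cdot\frac1{\Gamma^*(f)\,\Gamma^*(f/p)}}$$
*where $r,p,A,b$ are evaluated at the point $x$ of (2).*

The last factor tends to 1 when $f/\log g\to\infty$.

**Corollary 2 (regular maps).** *Take $q_d=1$ and all other weights zero. Theorem 1 gives the asymptotics of the labelled counts of [ELT],*
$$\mathcal N_{d,e}(g,j)=j!\,d^{\,j}F\big(g,\,2-2g+j(d-2)/2\big),$$
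*and, for $d=3$, of the number $6nF(g,n+2-2g)$ of rooted triangulations with $2n$ faces. For $d=3$,*
$$r=\frac1{10+2\cosh p},\quad x=2r^{3/2}\cosh\frac p2,\quad b^{-2}=\sqrt r\sinh\frac p2,\quad A=\frac{\sqrt r}3\sinh\frac p2-xp.$$
*For even $d$, with $H(p)=\sum_{0\le i<d/2}\binom{d-1}{i}\frac{\sinh((d-1-2i)p/2)}{\sinh(p/2)}$,*
$$r=H^{-\frac2{d-2}},\quad x=r-\binom{d-1}{d/2}r^{d/2},\quad b^{-2}=\frac{H'}H,\quad A=\frac{d-2}d\,r\sinh p-xp.$$

**Corollary 3 (large-genus free energies).** *For fixed $0<x<x_c$, as $g\to\infty$,*
$$\sum_fF(g,f)x^f\sim\frac{\kappa}{2\pi^{3/2}}\cdot\frac{b}{4\sqrt r\,\sinh^2(p/2)}\cdot\frac{\Gamma(2g-\frac52)}{A^{2g-5/2}}.$$

This is the leading-order law predicted from eigenvalue tunnelling in [MSW].

The proof computes the constant in the regime $f\gg g$, so the opposite extreme gives an independent check. For $d=3$ and $f=1$, Theorem 1 gives $6^n\Gamma(n)/\pi$ rooted maps, where $n=2g-1$. This agrees asymptotically with the classical exact count $2(6g-3)!/(12^g\,g!\,(3g-2)!)$.

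### 1.3 Method

We construct an approximate solution of the string equations and compare it with the true solution by a maximum principle. This strategy, including the use of the genus-shifted approximation in §7, is taken from the treatment of linear recurrences in [EFLW]. The form of the approximation is suggested by [MSW]. The constant comes from Painlevé I, as it does for Weil–Petersson volumes in [LX].

The main new steps are to extract an essentially positive linear recurrence from the string equations, uniformly in $f$ (§5), and to control all the nonlinear terms (§6).

Throughout, $c$ and $C$ are positive constants independent of $f$ and $g$.

## 2. The string equations

Consider paths with steps $+1,0,-1$ and heights in $\mathbb Z$ or in $\mathbb Z+\frac12$. Let $R,S$ be power series in $x$ and $\hbar$. An up step has weight 1, a level step at height $\ell$ has weight $S(x+\ell\hbar)$, and a down step from $\ell+\frac12$ to $\ell-\frac12$ has weight $R(x+\ell\hbar)$. Let $\mathbf L$ be the transfer matrix, and put
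$$\Phi^0=Q(\mathbf L)_{\frac12,-\frac12},\qquad\Phi^{1/2}=Q(\mathbf L)_{0,0},\qquad\Psi=\sum_{\substack{i<0<j\\ i,j\in\mathbb Z+1/2}}V(\mathbf L)_{ij}V(\mathbf L)_{ji}.$$
Reversing and reflecting paths shows that these polynomials are invariant under $\ell\mapsto-\ell$. The string equations
$$R=x+\Phi^0,\qquad S=\Phi^{1/2}\tag{3}$$
have a unique solution without constant term, found degree by degree. By reflection it is even in $\hbar$. For this solution,
$$\chi(\chi+1)F(g,f)=[x^f\hbar^{2g}]\,\Psi\qquad(g\ge1).\tag{4}$$

To see this, let $Z_N$ be the formal $N\times N$ Hermitian matrix integral with weight $e^{-\operatorname{tr}V/\hbar}$. Classically [BIZ],
$$\log Z_N=\text{const}+\tfrac12N^2\log\hbar+\sum F(g,f)\hbar^\chi N^f,$$
and the recurrence coefficients of the associated orthogonal polynomials satisfy (3) on the half-line. Every monomial of $\Phi^0$ contains $R(x)$, so $R(0)=0$. These coefficients are therefore $R(N\hbar)$ and $S((N+\frac12)\hbar)$. The second derivative of $\log Z_N$ in $1/\hbar$ is the variance of $\operatorname{tr}V$. By the variance formula for orthogonal polynomial ensembles, it equals $\Psi$ at $x=N\hbar$. This proves (4).

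Write $u^0=R$, $u^{1/2}=S$, and
$$u^\theta=\sum_g\hbar^{2g}u_g^\theta(x)=\sum_{f,g}u^\theta(f,g)x^f\hbar^{2g},\qquad\theta\in\{0,\tfrac12\}.$$
Then $u_0=(r,s)$. A *point* is a triple $(\theta,f,g)$ with $f\ge0$ and $g\ge1$. We exclude $(0,0,g)$, where all our arrays are zero.

Give $x,\hbar,R$ degree 2 and $S$ degree 1. Then (3) is homogeneous modulo $\Delta$. Hence $u$ is supported on the *admissible* points, those with $2(f+2g)\equiv2-2\theta\pmod\Delta$. If $\Delta$ is even then $S=0$, and we omit the component $\theta=\frac12$ everywhere.

A *marked monomial* is a monomial of $\Phi^\theta$, or of $\Psi$ with $\theta=0$, with one distinguished factor $u^{\theta'}(x+\ell\hbar)$. Necessarily $\theta'\equiv\theta+\ell\pmod1$. The path must descend across every intervening level, so the unmarked factors include
$$R\big(x\pm(\theta+i)\hbar\big),\qquad0\le i<j:=|\ell|+\theta'-\theta,\tag{5}$$
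where $\pm$ is the sign of $\ell$. Call the marked monomial *tight* if it has no other unmarked factors. A tight monomial has $\ell\ne0$.

Put $w=e^{p/2}$, $\widetilde P_k=P_k(w^k-w^{-k})$ and $\widetilde P=\sum_{k\ge1}\widetilde P_k$. Thus $\widetilde Q=\sqrt r(w-w^{-1})\mu$.

**Lemma 4.** *Vary the constant weights $(r,s)$ in the direction $\dot R(x+\ell\hbar)=\sqrt r\,e^{p\ell}$, $\dot S(x+\ell\hbar)=e^{p\ell}$. For every $p$,*
$$\dot\Phi^\theta=r^{1/2-\theta}\mu,\qquad\dot\Psi=\frac{\widetilde V^2}{4\sqrt r\sinh^2(p/2)}.$$

*Proof.* Conjugate $\mathbf L$ to symmetric form. It becomes the Toeplitz matrix with symbol $Z(z)=s+\sqrt r(z+z^{-1})$, and $\dot{\mathbf L}_{ij}=w^{i+j}[z^{j-i}]\frac12(z+2+z^{-1})$. By the product rule, the variation of $P(\mathbf L)_{ij}$ is
$$w^{i+j}[z^{j-i}]\frac{z+2+z^{-1}}2\,\frac{P(Z(zw))-P(Z(z/w))}{Z(zw)-Z(z/w)}=\frac{w^{i+j}}{\sqrt r(w-w^{-1})}\Big(\tfrac12\widetilde P_{|i-j|}+\sum_{k>|i-j|}\widetilde P_k\Big).$$
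This gives $\dot\Phi^{1/2}$. It also gives $\dot\Phi^0$, because in symmetric form $\Phi^0=\sqrt{R(x)}\,Q(\mathbf L)_{1/2,-1/2}$.

The sum of $w^{i+j}$ over $i<0<j$ with $j-i=n$ is $(w^n-w^{-n})/(w-w^{-1})$. Hence
$$\sqrt r(w-w^{-1})^2\dot\Psi=2\sum_{n\ge1}\widetilde V_n\Big(\tfrac12\widetilde V_n+\sum_{k>n}\widetilde V_k\Big)=\widetilde V^2.\qquad\square$$

When $\Delta$ is even, $\dot S$ contributes nothing to $\dot\Phi^0$ or $\dot\Psi$, by parity.

Write $\mu=\sum_{\ell\in\frac12\mathbb Z}\mu_\ell e^{p\ell}$. Each $\mu_\ell=\mu_{-\ell}$ is a polynomial in $\sqrt r,s$ with nonnegative coefficients. By Lemma 4, at constant weights,
$$\partial\Phi^\theta/\partial u^{\theta'}(x+\ell\hbar)=r^{\theta'-\theta}\mu_\ell.\tag{6}$$

## 3. Planar and fixed-genus estimates

### 3.1 The planar functions

Let $J(x)$ be the Jacobian of the right side of (1) with respect to $(r,s)$. By (6), its Perron eigenvalue is $\mu(x,0)$, with right and left eigenvectors
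$$\mathbf e=(r^{1/2-\theta})_\theta,\qquad\mathbf e^*=\tfrac\kappa2(r^{\theta-1/2})_\theta,\qquad\mathbf e^*\mathbf e=1.$$
The system (1) is positive, irreducible and nonlinear. By the Drmota–Lalley–Woods theorem [FS, §VII.6], $r$ and $s$ are holomorphic in $\sqrt{x_c-x}$ near $x_c$. Moreover $\mu(x,0)<1$ for $x<x_c$, and $1-\mu(x,0)$ has a simple zero in $\sqrt{x_c-x}$.

The series $r/x$ has period exactly $\Delta/\kappa$. Indeed $\log(r/x)=\partial_x^2\sum_fF(0,f)x^f$ [BIZ], and every degree sequence in $[3,D]$ with even sum is realised by a planar map. At any point of $|x|=x_c$ other than the $\Delta/\kappa$ rotations of $x_c$, we therefore have $|r(x)|<r(x_c)$. There $J(x)$ has spectral radius less than 1, and $r,s$ are analytic.

Put $G=(I-J)^{-1}$ and $\delta=\delta(x)=1-x/x_c$. The series $G$ has nonnegative coefficients. The only possible nonzero entry of $J(0)$ is the entry $(\frac12,0)$. Hence
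$$G^{\theta\theta'}(x)\le C\delta^{-1/2}x^{\theta'-\theta}.\tag{7}$$

**Lemma 5.**

(a) *Near $x_c$, the function $p/\delta^{1/4}$ is holomorphic in $\sqrt\delta$ and nonzero. Near $0$, the functions $xe^p$ and $b$ are holomorphic and nonzero, and $xe^p\to z_*^2$, where $z_*>0$ solves $Q(z_*)=z_*$. With $A_0=A(0)$, we have $A=A_0-xp-x+O(x^2)$.*

(b) *The function $xp/A$ increases from $0$ to $\infty$ and has positive derivative.*

(c) *At $p=p(x)$ we have $A=\widetilde V-xp$.*

*Proof.* (a) Near $x_c$, apply the implicit function theorem in the variable $p^2$. Near $0$, put $z=\sqrt x\,e^{p/2}$. Then $\mu$ is holomorphic in $(x,z)$ near $(0,z_*)$ and equals $Q(z)/z$ at $x=0$. Apply the implicit function theorem again, and integrate $p$.

(b) The functions $\sqrt{r(e^y)}$ and $s(e^y)$ are log-convex (or $s=0$), so $\mu(e^y,p)$ is convex. Thus $p(e^y)$ is concave and strictly decreasing, and $\varphi(y)=e^yp(e^y)$ is strictly log-concave. Since $A=\int_y^{\log x_c}\varphi$, we get $-\varphi=\int_y^{\log x_c}\varphi'<(\varphi'/\varphi)A$. This says $(\varphi/A)'>0$. The limits follow from (a).

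(c) Write $P'_k$ for $(P')_k$. We have $kP_k=\sqrt r(P'_{k-1}-P'_{k+1})$, and (1) says $V'_0=0$ and $\sqrt r\,V'_1=x$. Regrouping sums gives
$$2\partial_p\widetilde V=2x+\sqrt r(w-w^{-1})\widetilde{V'},\qquad\partial_x\widetilde V=\big(s'+(\sqrt r)'(w+w^{-1})\big)\widetilde{V'}.$$
Now $\widetilde{V'}=\sqrt r(w-w^{-1})(1-\mu)$ vanishes at $p=p(x)$. So $\widetilde V-xp$ has total derivative $-p$, and it vanishes at $x_c$. $\square$

In particular, on $(0,x_c)$,
$$A\asymp\delta^{5/4},\qquad b\asymp\delta^{-1/8},\qquad p\asymp\delta^{1/4}\log(ex_c/x),\qquad e^p\asymp1/x.$$
By (a) and compactness, $r,p,A,b$ extend holomorphically to the discs
$$\zeta=xe^{\delta\tau},\qquad|\tau|\le c.\tag{8}$$
On these discs each equals its value at $x$ times $1+O(|\tau|)$, and $p(\zeta)=p(x)+O(1)$, uniformly in $x$.

Unless stated otherwise, $x$ now denotes the solution of (2). For $f=0$ we use the values of $x$ and $\sigma$ belonging to $f=1$. Put
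$$\varepsilon=\frac A{2g},\qquad\nu=f\delta,\qquad m=f+2g.$$
For $f\ge1$ the estimates above give
$$\nu\asymp\sigma^2\delta^2\asymp\min(f,g),\qquad p\le C\log2g,\qquad\frac{c\,\nu}{\log2g}\le gx\le C\nu.\tag{9}$$
Define
$$E_\alpha=\Gamma(\alpha)A^{-\alpha},\qquad\omega^\theta(f,g)=\frac{r^{1/2-\theta}\,b\,E_{2g-1/2}}{x^f\sqrt{2\pi\sigma^2}},\qquad\lambda=\frac\Delta{2\pi^{3/2}}.$$

### 3.2 Fixed genus

Taylor expansion of (3) gives, for $g\ge1$,
$$u_g=G\sum\prod_i\frac{\ell_i^{k_i}}{k_i!}\,\partial_x^{k_i}u^{\theta_i}_{g_i}.\tag{10}$$
The sum runs over the monomials $\prod_iu^{\theta_i}(x+\ell_i\hbar)$ of the vector $\Phi$, with their coefficients. With $t_i=2g_i+k_i$, the indices satisfy $\sum t_i=2g$ and all $g_i<g$.

**Lemma 6.** *For fixed $g\ge0$, $u^\theta(f,g)=O(f^{(5g-3)/2}x_c^{-f})$. For fixed $g\ge1$, the ratio $u^\theta(f,g)/\omega^\theta(f,g)$ has a limit $\lambda_g$ as $f\to\infty$ through admissible points. Moreover $\lambda_g\to\lambda$ as $g\to\infty$.*

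*Proof.* Put $\xi=x_c-x$, and evaluate constants at $x_c$. Let $\Lambda$ be the derivative of the Perron eigenvalue, as a function of $(r,s)$, in the direction $\mathbf e$. Let $\mu''=\partial_p^2\mu(x_c,0)$. The identity $kP_k=\sqrt r(P'_{k-1}-P'_{k+1})$ gives
$$\mu(x,0)=Q'_0+Q'_1,\qquad\mu''=\frac{\sqrt r}{12}(3Q''_0+4Q''_1+Q''_2)=\frac{\kappa\sqrt r\,\Lambda}6.$$
Expand (1) at $x_c$ and apply $\mathbf e^*$. This yields $u_0-u_0(x_c)\sim-\mathbf e\,v_0$, where
$$v_0=\gamma\sqrt\xi,\qquad\gamma^2=\frac\kappa{\Lambda\sqrt r}=\frac{\kappa^2}{6\mu''},\qquad G\sim\frac{\mathbf e\,\mathbf e^*}{\Lambda v_0}.$$

We show inductively that $u_g\sim-\mathbf e\,v_g$, where $v_g$ is a multiple of $\xi^{(1-5g)/2}$. Consider a term of (10) with $k$ derivatives in total and $n$ factors having $t_i>0$. It is $O(\xi^{(n-1)/2+k/4-5g/2})$. Only $(n,k)=(1,2)$ and $(2,0)$ contribute at leading order, and they give
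$$\Lambda\sum_{h=0}^gv_hv_{g-h}=\mu''v_{g-1}''.$$
Thus $v_g=\gamma\alpha^{2g}y_g\xi^{(1-5g)/2}$, where $\alpha^2=6\mu''/(\Lambda\gamma)$ and $\sum y_g\xi^{(1-5g)/2}$, with $y_0=1$, is the formal solution of $y^2-y''/6=\xi$. Kapaev's theorem ([Ka, §3]; see [GIKM] for this normalisation) states that
$$y_g=-\tau_g\frac{3^{1/4}}{2\pi^{3/2}}\,\Gamma(2g-\tfrac12)\Big(\frac{8\sqrt3}5\Big)^{1/2-2g},\qquad\tau_g\to1.$$
From $p^2\sim2\Lambda v_0/\mu''$ we get $A\sim\frac{8\sqrt3}5\xi^{5/4}/\alpha$ and $b^2A\sim4\xi/(5\mu'')$. Substituting,
$$u_g^\theta\sim\frac{\kappa\tau_g}{2\pi^{3/2}}\,r^{1/2-\theta}b\,E_{2g-1/2}\qquad(x\to x_c).$$

By (10), $u_g$ is algebraic, and its singularities in $|x|\le x_c$ are the $\Delta/\kappa$ rotations of $x_c$. They contribute equally at admissible points. Apply singularity analysis [FS, Ch. VI]. As $f\to\infty$, both $f\delta$ and $\sigma^2\delta^2$ tend to $a=5g/2$, so
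$$\lambda_g=\lambda\tau_g\,\frac{\sqrt{2\pi}\,a^{a-1}e^{-a}}{\Gamma(a-\frac12)}.$$
This tends to $\lambda$ by Stirling's formula. $\square$

### 3.3 An approximate solution of the linearised equations

**Lemma 7.** *There is a function $\beta$, holomorphic and $O(x^{-1}\delta^{-1/2})$ on the discs (8), such that*
$$e^{-A/\hbar}\,r^{1/2-\theta}\,b\,\big(1+(-1)^{2\theta}\hbar\beta\big)$$
*solves the linearisation of (3) at $u_0$ at relative orders $\hbar^0$ and $\hbar^1$.*

*Proof.* Evaluate at $u=u_0$ the coefficients
$$\mu^\theta_\ell(x,\hbar)=\frac{r(x+\ell\hbar)^{1/2-\theta'}}{r(x)^{1/2-\theta}}\,\frac{\partial\Phi^\theta}{\partial u^{\theta'}(x+\ell\hbar)}.$$
The polynomials $\Phi^0$ and $\Phi^{1/2}$ are obtained by applying $R\,\partial_R$ and $\partial_S$, at one site, to $\operatorname{tr}\sum q_k\mathbf L^k/k$. Equality of mixed derivatives gives $\mu_\ell^\theta(x,\hbar)=\mu_{-\ell}^{\theta'}(x+\ell\hbar,\hbar)$. Reflection gives $\mu^\theta_{-\ell}(x,\hbar)=\mu^\theta_\ell(x,-\hbar)$. Therefore
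$$\mu_\ell^\theta=\mu_\ell+\hbar\big(\tfrac\ell2\mu_\ell'+(-1)^{2\theta}d_\ell\big)+O(\hbar^2),$$
where $d_\ell=0$ for integer $\ell$. By (5), $d_\ell=O(x^{|\ell|-1}\delta^{-1/2})$.

At order $\hbar^0$ the equation is $\mu=1$. At order $\hbar^1$ it is
$$\sum_\ell e^{p\ell}\Big(\tfrac\ell2\mu_\ell'b+\ell\mu_\ell b'+\tfrac{\ell^2}2\mu_\ell p'b\Big)+(-1)^{2\theta}b\sum_{\ell\notin\mathbb Z}(d_\ell-2\beta\mu_\ell)e^{p\ell}=0.$$
The first sum is $\frac1{2b}\frac d{dx}(b^2\partial_p\mu)=0$. If $\Delta$ is even, take $\beta=0$. Otherwise solve for $\beta$. The sum $\sum_{\ell\notin\mathbb Z}\mu_\ell e^{p\ell}$ is positive and has positive limits at both ends of $(0,x_c)$, which gives the bound after shrinking the discs if necessary. $\square$

## 4. The comparison array

Put $L=\log^2g$ and $Y=g^\eta$. Here $\eta\in(0,\frac1{10})$ is a small constant depending only on $D$, fixed in §5.2.

### 4.1 Many faces

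For $f\ge Y/4$ define
$$U_g^\theta=r^{1/2-\theta}b\,\big(E_{2g-1/2}+(-1)^{2\theta}\beta E_{2g-3/2}\big),\qquad\Omega_{\rm I}^\theta(f,g)=\frac1{2\pi i}\int U_g^\theta(\zeta)\frac{d\zeta}{\zeta^{f+1}}.$$
The integral is over the arc $\zeta=xe^{\delta\tau}$, $\tau\in[-ic_0,ic_0]$, with $c_0$ small and fixed.

As a function of $\tau$, the phase $-2g\log A(\zeta)-f\log\zeta$ is stationary at $0$. Its second derivative there is $\sigma^2\delta^2\asymp\nu$, and its third derivative is $O(\nu)$ on the disc. Also $\varepsilon\beta=O(1/(gx))$. Laplace's method therefore gives
$$\Omega_{\rm I}=\omega\,\big(1+O(\nu^{-1/2})\big).\tag{11}$$
The integral of the absolute value is $O(\omega)$, and at the endpoints the integrand is $e^{-c\nu}$ times its central value or less.

Suppose that $|g-g'|\le CL$ and $|f-f'|\le CL/\delta$. The saddle point for $(f',g')$ lies at $\tau=O(L/\nu)$, and the phase there differs from its value at $\tau=0$ by $O(L^2/\nu)$. Hence
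$$\Omega_{\rm I}^{\theta'}(f',g')\sim r^{\theta-\theta'}\varepsilon^{2(g-g')}x^{f-f'}\,\Omega_{\rm I}^\theta(f,g).\tag{12}$$
By Cauchy's theorem, $\Omega_{\rm I}(f',g')$ may also be computed on the arc of $(f,g)$, with relative error $O(e^{-c\nu})$.

### 4.2 Few faces

Let $(z)_M=z(z+1)\cdots(z+M-1)$ and $\pi_\theta(M,f)=[z^f](z+\theta)_M/M!$. Define
$$\Omega_{\rm II}^\theta(f,g)=\sqrt{2\pi}\,b(0)\,z_*^{2-2\theta}\,\Gamma(m)A_0^{-m}\,\pi_\theta(M,f),\qquad M=\lfloor mz_*^2/A_0\rfloor.$$

**Lemma 8.** *Let $N=f/p=x/\varepsilon$. Uniformly for $1\le f\le5Y$,*
$$\frac{\Omega_{\rm II}^\theta}{\omega^\theta}\sim\frac{\sqrt{2\pi}\,N^{N+\theta-1/2}e^{-N}}{\Gamma(N+\theta)\,\Gamma^*(f)}.$$
*If also $f\ge Y/4$, the ratio is $1+O(Y^{-1/2})$.*

*Proof.* Let $X$ be a sum of independent Bernoulli variables with means $N/(N+\theta+i)$, $0\le i<M$. Then
$$\pi_\theta(M,f)=N^{-f}\,\frac{(N+\theta)_M}{M!}\,\mathbb P(X=f).$$
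Lemma 5(a) and Stirling's formula give the following, each with relative error $O(f^2/g)$:
$$M\approx z_*^2/\varepsilon,\quad M^N\approx N^Ne^f,\quad\frac{(N+\theta)_M}{M!}\approx\frac{M^{N+\theta-1}}{\Gamma(N+\theta)},\quad E_{2g-1/2}\approx\Gamma(m)A_0^{-m}\varepsilon^{f+1/2}e^{f+N}.$$
To the same accuracy,
$$\frac{\Omega^\theta_{\rm II}}{\omega^\theta}\approx\frac{\sqrt{2\pi}\,N^{N+\theta-1/2}e^{-N}}{\Gamma(N+\theta)}\,\sqrt{2\pi\sigma^2}\;\mathbb P(X=f).$$
We have $\mathbb EX=f+O(1)$, and both $\operatorname{Var}X$ and $\sigma^2$ equal $f-N+O(1)$, with $N=o(f)$.

For any sum of independent Bernoulli variables, the point probabilities differ from the corresponding Gaussian density by $O(1/\operatorname{Var}X)$ (see [Pi]). So $\sqrt{2\pi\sigma^2}\,\mathbb P(X=f)=1+O(f^{-1/2})$ as $f\to\infty$. For fixed $f$, the variable $X-(1-2\theta)$ converges to a Poisson variable of mean $f$. Then $\mathbb P(X=f)\to e^{-f}f^f/f!$, which gives the factor $1/\Gamma^*(f)$. $\square$

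We need three further estimates. They hold at points with $f\le4Y$, for $M'=M+O(L)$.

For elementary symmetric functions of $y_1\ge y_2\ge\dots>0$, one has $\sum_{i>n}y_i\le(n+1)e_{n+1}/e_n\le\sum_iy_i$. Therefore
$$\tfrac12\log M\le(f+2\theta)\frac{\pi_\theta(M',f+1)}{\pi_\theta(M',f)}\le2\log M,\tag{13}$$
and the upper bound holds for all $f\le M'$. Multiplying by one more linear factor then gives
$$\pi_\theta(M'+1,f)=\pi_\theta(M',f)\big(1+O(Y/m)\big).\tag{14}$$
Finally, for $\alpha\in\frac12\mathbb Z$ with $|\alpha|\le2D$, and for $|a|\le CL$,
$$\Big|[z^{f-a}]\frac{(\alpha\pm z)_{M'}}{M'!}\Big|\le(CY)^{|a|+O(1)}\,m^{\alpha-\theta}\,\pi_\theta(M,f),\tag{15}$$
where the $O(1)$ depends only on $D$.

For $\alpha\in\{0,\frac12\}$, (15) follows from (13), (14) and the relation $\pi_{1/2}/\pi_0=m^{1/2}Y^{O(1)}$, which Lemma 8 gives for $f\ge1$. To raise such an $\alpha$ by an integer $n$, use $(z+\alpha)_n(z+\alpha+n)_{M'}=(z+\alpha)_{M'+n}$, noting that $(z+\alpha)_n$ has a positive coefficient in degree 0 or 1. To lower it by $n$, dominate coefficientwise by $(z+n)^n(z+\alpha)_{M'-n}$.

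### 4.3 Gluing

For large $g$ put
$$\Omega=\vartheta\,\Omega_{\rm I}+(1-\vartheta)\,\Omega_{\rm II},\qquad\vartheta=\min\big(1,\max(0,f/Y-1)\big).$$
For the finitely many remaining $g\ge1$ put $\Omega=\omega$. Then $\Omega>0$ at every point. By (9), (11), (13) and Lemma 8,
$$\Omega^0\sim\frac{\omega^0}{\Gamma^*(f)\Gamma^*(f/p)},\qquad\Omega^\theta=(2g)^{O(1)}\,\Gamma(2g)A^{-2g}x^{-f}\delta^{3/2}.\tag{16}$$
By (12) and (14), we also have $\Omega(f,g-1)=O(g^{-2})\,\Omega(f,g)$.

## 5. The linear part of the recurrence

In each term of (10), mark a factor with the largest $t_i$, give it index 1, and put $t=2g-t_1$. Fix an integer $T\ge2D$, to be chosen in §6. In the terms with $t\le T$, the unmarked factors have bounded genus. We regard these terms as linear in the marked factor.

For a marked monomial of $\Phi^{\theta''}$, write the product of $G^{\theta\theta''}$, its coefficient and its unmarked factors as $\sum_t\hbar^tH_t(x)$. Let $H_{t,a}=[x^a]H_t$. For an array $v$ define
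$$(\mathcal Lv)^\theta(f,g)=\sum H_{t,a}\,\ell^k\binom{f'}k\,v^{\theta'}(f',g'),\qquad f'=f-a+k,\quad g'=g-\frac{k+t}2.$$
The sum is over marked monomials and integers $a,k,t\ge0$ with
$$a\le f,\qquad t\le T,\qquad k+t\text{ even},\qquad0<k+t\le L,\qquad a+t\le L(1+f/g).$$
All estimates below remain valid if the last two cutoffs are changed by bounded factors.

Collect the terms with the same $(\theta',f',g')$, and let $K=|\mathcal L|$ be the operator whose coefficients are the absolute values of these sums. Both $\mathcal L$ and $K$ lead from admissible points only to admissible points.

Define $\mathcal L_\Psi$ in the same way from $\Psi$, omitting $G$ and allowing $k=t=0$. Put
$$\mathcal E=(f+Y)^{-5/4}+g^{-5/4},\qquad\psi(x)=\frac{(A+xp)^2}{4r\sinh^2(p/2)}.$$
By Lemmas 4 and 5, $\psi=\dot\Psi/\sqrt r$, and $\psi\asymp1$ on $(0,x_c)$.

**Proposition 9.** *As $g\to\infty$, uniformly at all points, admissible or not:*

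(a) *$\mathcal L\Omega=(1+O(\mathcal E))\Omega$ and $K\Omega=(1+O(\mathcal E))\Omega$.*

(b) *If $f\le g^{9/10}$, the terms with $f'\le f+1$ contribute $O(g^{-c})\Omega$ to $K\Omega$.*

(c) *$\mathcal L_\Psi\Omega=(\psi+o(1))\Omega^0$ and $|\mathcal L_\Psi|\Omega=O(\Omega^0)$.*

We prove these statements for $\Omega_{\rm I}$ when $f\ge Y/2$, and for $\Omega_{\rm II}$ when $f\le3Y$. This suffices. In the overlap, the two arrays differ by a relative $O(Y^{-1/2})$, and $\vartheta$ varies by $O(L/Y)$ within the sum. Gluing therefore adds an error $O(LY^{-3/2})=O(\mathcal E)$.

### 5.1 Proof for many faces

For a power series write $\|H\|_y=\sum_a|[x^a]H|\,y^a$. By Lemma 6, for fixed $(h,k)\ne(0,0)$,
$$\varepsilon^{2h+k}\|\partial^ku_h\|_x\le C\delta^{1/2}g^{-2h-k}\le Cx\,\delta^{1/2}(gx)^{-2h-k}.$$
Also $\|u_0\|_x\le Cx$. With (5) and (7), this gives
$$\|H_0\|_x\le C\delta^{-1/2}x^{|\ell|+\theta'-\theta},\qquad\varepsilon^t\|H_t\|_x\le C(gx)^{-t}x^{|\ell|+\theta'-\theta}\quad(1\le t\le T).\tag{17}$$
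The same bounds hold for the norms at $x(1+\delta/2)$. So the part of $H_t$ beyond the cutoff on $a$ satisfies (17) with an extra factor $e^{-cL}$.

By (12) and $\varepsilon f=xp$, a term of $\mathcal L\Omega_{\rm I}$ divided by $\Omega_{\rm I}^\theta(f,g)$ equals
$$(1+o(1))\,H_{t,a}\,x^a\,\varepsilon^t\,r^{\theta-\theta'}\frac{(\ell p)^k}{k!}.\tag{18}$$
Since $e^p\asymp1/x$, the terms with a given $t\ge1$ have total relative size $O((gx)^{-t})$. By (9), those with $t\ge2$ contribute $O(\nu^{-3/2})=O(\mathcal E)$.

*Positivity.* The terms with $t=0$ are nonnegative. A term with $t=1$ has odd $k$, so it vanishes unless $\ell\ne0$. The series $H_1$ arises by differentiating one planar factor, so $|H_{1,a}|\le C(a+1)H_{0,a+1}$. Thus the term with indices $(t,k,a)=(1,k,a)$ is bounded by $CL^2/\nu$ times the term $(0,k+1,a+1)$, which has the same $(\theta',f',g')$.

The terms with $t\le1$ therefore combine into nonnegative coefficients. For (a), it remains to show that they sum to $(1+O(\nu^{-3/2}))\Omega_{\rm I}$.

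*The main sum.* Compute every $\Omega_{\rm I}(f',g')$ on the arc of $(f,g)$, and integrate by parts $k$ times. The boundary terms have relative size $e^{-c\nu+O(L)}$. Up to negligible errors, the sum becomes
$$\frac1{2\pi i}\int\sum_{t\le1}\sum_kH_t(\zeta)\,\frac{\ell^k}{k!}\,\partial^kU^{\theta'}_{g-(k+t)/2}(\zeta)\,\frac{d\zeta}{\zeta^{f+1}},\tag{19}$$
summed over marked monomials.

Since $\partial E_{\alpha-1}=pE_\alpha$, for any function $B$ we have the exact identity
$$\partial^k(BE_{\alpha-k})=\sum_iB_{k,i}E_{\alpha-i},\qquad\text{where }\sum_iB_{k,i}\hbar^i=(p+\hbar\partial)^kB.$$
Take $B=r^{1/2-\theta'}b$ and $\alpha=2g+O(1)$. By Leibniz's rule, $B_{k,i}$ is a sum of at most $\binom ki(k+1)^i$ products. By Cauchy's estimates on (8), each is at most $i!\,(C/(x\delta))^i|p^{k-i}B|$. Hence, on the arc,
$$|B_{k,i}E_{\alpha-i}|\le(Ck^2/\nu)^i\,|p^kBE_\alpha|.$$
The part of $U$ containing $\beta$ obeys the same bound with an extra factor $C/(gx)$.

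Expand (19) in this way. Define the order of a term to be $t+i$, plus one if it contains $\beta$. The terms of order at least 2 have total relative size $O(L^4(gx)^{-2})=O(\nu^{-3/2})$. Here the factor $\delta^{-1/2}$ in (17) is harmless, because $t=0$ forces $k\ge2$, and
$$\sum_{k\ge2}|\ell p|^k/k!\le C\delta^{1/2}x^{-|\ell|}.$$

In the terms of order 0 and 1 we may remove the cutoff on $k$, since $|p|\le C\log g$. We may also include the terms with $k+t$ odd, since they cancel by reflection.

Let $\mathcal J$ be the linearisation of $\Phi$ at $u_0$. What remains is exactly the first two orders of $G(\mathcal J-J)$ applied to the function of Lemma 7, with $\hbar^ie^{-A/\hbar}$ replaced by $E_{2g-1/2-i}$. By that lemma it equals $G(I-J)U_g=U_g$. This proves (a).

For (b), note that $x\le Cg^{-1/10}$ and that we need only consider $t=0$ and $\ell\ne0$. If $f'\le f+1$, then $a>D$ or $k\le D+1$. By (17) and (18), these two cases contribute $O(x)$ and $O(x^{1/2}p^{D+1})$.

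For (c), the bounds (17) hold without the factor $\delta^{-1/2}$. The terms with $t\ge1$ contribute $o(1)$. Summing (18) over $t=0$, using reflection, gives $\dot\Psi/\sqrt r+o(1)$, with bounded absolute sum.

### 5.2 Proof for few faces

Group the terms by marked monomial and by $n=a+t$, so that $f'+2g'=m-n$. Put $h_n(z)=\sum_{a+t=n}H_{t,a}z^a$. Its coefficients are $O(C^n)$. Let
$$P(z)=\sqrt{2\pi}\,b(0)\,z_*^{2-2\theta'}\,\Gamma(m-n)A_0^{n-m}\,\frac{(z+\theta')_{M'}}{M'!},$$
where $M'$ is the value of $M$ at $m-n$. Ignore for the moment the condition $0<k+t\le L$. Then the group contributes
$$\tfrac12[z^f]\,h_n(z)\big(P(z+\ell)+(-1)^{m-n}P(-z-\ell)\big).\tag{20}$$
By (15) with $\alpha=|\ell|+\theta'$, the sum of the absolute values of its terms is at most
$$(CY)^{n+O(1)}\,m^{|\ell|+\theta'-\theta-n}\,\Omega^\theta_{\rm II}(f,g).$$

By (5) and the form of $J(0)$, the exponent of $m$ is at most $-\frac12$ for all groups except those we call *principal*. In a principal group the monomial is tight, $\theta''=\theta$ and $n=j$. The other groups thus have total relative size $Y^{O(1)}m^{-1/2}$. All exponents $O(1)$ here depend only on $D$. We fix $\eta$ so small that these errors, and those below, are $O(g^{-1/4})$, which is $O(\mathcal E)$.

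For $\mathcal L$, the terms of a principal group are nonnegative, and mirror images contribute equally. Take a principal group with $\ell>0$, whose monomial has coefficient $q$. Then $h_j=q\,(z+\theta)_j$, and
$$(z+\theta)_j\,(z+\ell+\theta')_{M'}=(z+\theta)_{M'+j}.$$
By (14),
$$[z^f]\,h_j(z)P(z+\ell)=q\,z_*^{2\ell}\,\big(1+O(Y/m)\big)\,\Omega^\theta_{\rm II}(f,g).$$
By (15), the other half of (20) has relative size $Y^{O(1)}m^{-2\ell}$, and the terms with $k\le D+1$ have relative size $Y^{O(1)}m^{-\ell}$. By (13), the terms with a given $k$ have relative size at most $g^C(C\log g)^k/k!$. So restoring the condition $0<k+t\le L$ costs $O(g^{-1/4})$.

Consequently $\mathcal L\Omega_{\rm II}/\Omega_{\rm II}$ and $K\Omega_{\rm II}/\Omega_{\rm II}$ both equal
$$\sum_{\text{tight},\ \ell>0}q\,z_*^{2\ell}+O(g^{-1/4}).$$
By (5) and $xe^p\to z_*^2$, this sum is the limit of $r^{\theta-1/2}\dot\Phi^\theta=\mu(x,p(x))=1$ as $x\to0$. This proves (a).

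For $\Psi$ the corresponding sum is $\psi(0+)$, which proves (c). Principal terms of $\mathcal L$ have $a\le D$, and those with $k\le D+1$ are negligible, which proves (b). $\square$

### 5.3 A barrier

Put $W=(f+g^\eta)^{-1/5}-g^{-1/20}$.

**Lemma 10.** *For every $C_1$, all sufficiently large $g$, and all constants $\rho\in[0,2]$,*
$$K\big((\rho+W)\Omega\big)\le(\rho+W-C_1\mathcal E)\,\Omega.$$

*Proof.* Normalise the terms of $K\Omega$ to a probability distribution on $(\theta',f',g')$. By Proposition 9(a), it suffices to show that the mean decrease of $W$, divided by $\mathcal E$, tends to infinity uniformly.

Since $g'\le g-1$, the term $-g^{-1/20}$ decreases by at least $cg^{-21/20}$. Put $y=f+g^\eta$.

If $f\le g^{9/10}$, the increment of $y$ is $O(L)$, and its mean is at least 1 by Proposition 9(b). By Taylor's formula, $y^{-1/5}$ decreases in mean by at least $cy^{-6/5}$.

If $f>g^{9/10}$, the relative increment of $y$ is $O(L/\nu)$. So $y^{-1/5}$ changes by $O(Lg^{-27/25})$, while $\mathcal E\le2g^{-9/8}$. Both are $o(g^{-21/20})$. $\square$

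In particular, $\Theta=(2+W)\Omega$ satisfies $\Theta\asymp\Omega$, and $K\Theta\le\Theta$ for large $g$.

## 6. The nonlinear terms

**Proposition 11.** *If $T$ is large enough, then $u=O(\Omega)$ and*
$$u=\mathcal Lu+O(g^{-2}\Omega),\qquad[x^f\hbar^{2g}]\Psi=\mathcal L_\Psi u+O(g^{-2}\Omega^0).$$

*Proof.* Let $B_0=1$. Let $B_g$ be the larger of 1 and the supremum of $|u|/\Theta$ over all points of genus at most $g$. It is finite by Lemma 6. Besides $\|H\|_y$ we use the norm $\|H\|_{y,\infty}=\sup_a|[x^a]H|\,y^a$.

*Step 1: bounds at an arbitrary radius.* Let $\bar x$ be the saddle point for $(f,h)$, where $f,h\ge1$, and let $0<y<x_c$. By Lemma 5(b),
$$\varrho=\frac{A(y)^{-2h}y^{-f}}{A(\bar x)^{-2h}\bar x^{-f}}\ge1.$$
Since $(f/h)\log(x_c/\bar x)$ is bounded, also $\varrho\ge\varrho^{1/h}\ge c\,(A(\bar x)/A(y))^2$. Together these give $\varrho\ge c\,(\delta(\bar x)/\delta(y))^{3/2}$. Hence (16) yields
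$$\|u_h\|_{y,\infty}\le B_h(2h)^C\,\Gamma(2h)A(y)^{-2h}\delta(y)^{3/2}.$$
The coefficient $f=0$ obeys this bound too, since there $A(\bar x)^{-2h}\le CA_0^{-2h}$.

Apply the bound at the radius $y(1+\delta(y)/2h)$ and sum a geometric series. This gives the same bound for $\|u_h\|_y$, with $\delta(y)^{1/2}$ in place of $\delta(y)^{3/2}$. In genus zero, Lemma 6 gives $\|u_0'\|_y+\|u_0''\|_{y,\infty}\le C\delta(y)^{-1/2}$.

*Step 2: one term of (10).* Return to the saddle point $x$ of $(f,g)$, with $g$ large, and put
$$Z_i=(e\varepsilon)^{t_i}\frac{\ell_i^{k_i}}{k_i!}\,\partial^{k_i}u_{g_i}^{\theta_i}.$$
Both norms satisfy $\|\partial^kH/k!\|_x\le\rho^{-k}\|H\|_{x+\rho}$.

First take $\rho=C'\delta/g$ with $C'$ large. Then $e\varepsilon|\ell_i|/\rho\le\delta^{1/4}/e$, and $A(x+\rho)\ge A(x)(1-C\log g/g)$. For $t_i\ge1$, Step 1 gives
$$\|Z_i\|_x\le g^CB_{g_i}\,e^{-k_i}(g_i/g)^{2g_i}\,\delta^{1/2+k_i/4}.\tag{21}$$
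For $t_i\ge2$, the norm $\|Z_i\|_{x,\infty}$ obeys (21) with an extra factor $\delta$. Taking instead $\rho=(x_c-x)/2$ gives
$$\|Z_i\|_x\le B_{g_i}(Ct_i/g)^{t_i}\delta^{1/2}\qquad(t_i\ge1).\tag{22}$$

For $i\ge2$ we have $g_i\le g/2$, so $e^{-k_i}(g_i/g)^{2g_i}\le2^{-t_i}$. Factors with $t_i=0$ have bounded norm. Now use
$$\Big\|G\prod_iZ_i\Big\|_{x,\infty}\le\|G\|_x\,\|Z_1\|_{x,\infty}\prod_{i\ge2}\|Z_i\|_x.$$
The factor $\delta^{-1/2}$ from $G$ is absorbed, because either $t\ge1$ or $k_1\ge2$. By (16), $(e\varepsilon)^{2g}x^f\Omega\ge g^{-C}\delta^{3/2}$. So the coefficient of $x^f$ in this term is at most
$$g^Ce^{-k_1}\min(Ct/g,\tfrac12)^t\Big(\prod_iB_{g_i}\Big)\,\Omega.$$

There are $g^{O(1)}$ terms. For $t\le T$, the parts removed by the cutoffs gain a factor $e^{-cL}$. This comes from $e^{-k_1}$, or from estimating $H_t$ at the radius $x(1+\delta/2)$. Therefore
$$|u-\mathcal Lu|\le C\big(g^{-2}B_{g-1}+\mathcal R_g\big)\Omega,\qquad\mathcal R_g=g^{C_0}\max_{t>T}\ \min(C_0t/g,\tfrac12)^t\prod_iB_{g_i},\tag{23}$$
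where the maximum is over terms of (10), and $C_0$ does not depend on $T$. Fix $T\ge\max(2D,C_0+2)$.

*Step 3: boundedness.* From (23) and $K\Theta\le\Theta$,
$$B_g\le(1+Cg^{-2})B_{g-1}+C\mathcal R_g.$$
In particular $B_g\le C\max\prod B_{g_i}$, where the maximum is over $g_i<g$ with $\sum g_i\le g$. By induction, $B_g\le C_2^{2g-1}$ for some $C_2$ and all $g\ge1$.

It follows that $\prod_{i\ge2}B_{g_i}\le C_2^t$. So the terms of $\mathcal R_g$ with $t\le g/(4C_0C_2)$ are $O(g^{-2}B_{g-1})$. For the others we use the factor $2^{-t}$. This gives
$$B_g\le(1+Cg^{-2})B_{g-1}+Ce^{-cg}\max\prod_iB_{g_i}.$$

Let $\rho=\limsup B_g^{1/g}$, which is finite. The products have boundedly many factors, so the last inequality gives $\rho\le\max(1,e^{-c}\rho)$. Thus $\rho=1$. The last term is then summable in $g$, so $B_g$ is bounded.

The estimate for $u-\mathcal Lu$ now follows from (23). Step 2 applies to $\Psi$ in the same way, with no factor $G$ to absorb. $\square$

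## 7. Proofs of the main results

**Proposition 12.** *As $g\to\infty$, $u/\Omega\to\lambda$ uniformly on admissible points.*

*Proof.* Put $\mathcal D=|u-\lambda\Omega|$. By Propositions 9 and 11, there is a $C_1$ such that
$$\mathcal D\le K\mathcal D+C_1\mathcal E\,\Omega\tag{24}$$
for large $g$.

Let $\Theta^-(f,g)=\Theta(f,g-1)$. Apart from the cutoffs, the coefficients of $K$ depend on $g$ and $g'$ only through $g-g'$. The cutoffs at $(f,g)$ are also permissible at $(f,g-1)$. So Lemma 10 gives $K\Theta^-\le\Theta^-$ for large $g$.

Fix $\rho\in(0,1)$. By Lemma 6 and (11), we can choose $g_*$ so large that the preceding inequalities and Lemma 10 hold for all $g\ge g_*/2$, and that each such $g$ satisfies
$$g^{-1/20}\le\rho,\qquad\limsup_{f\to\infty}\mathcal D/\Omega<\rho\quad\text{along admissible points}.$$
In the strip $g_*/2\le g\le g_*$, the inequality $\mathcal D\le(2\rho+W)\Omega$ then fails at only finitely many admissible points. Hence, for some $C_3$,
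$$\mathcal D\le(2\rho+W)\,\Omega+C_3\Theta^-\tag{25}$$
at all admissible points of the strip.

The operator $K$ is nonnegative, preserves admissibility, and lowers $g$ by an amount between 1 and $L$. By (24) and Lemma 10, the bound (25) extends by induction to all $g>g_*$. As $g\to\infty$, both $W$ and $\Theta^-/\Omega$ tend to zero uniformly. So $\limsup_g\sup_f\mathcal D/\Omega\le2\rho$, and $\rho$ was arbitrary. $\square$

**Proof of Theorem 1.** If $\Delta\mid2\chi$, then $\mathcal L_\Psi$ involves only admissible points, by homogeneity modulo $\Delta$. Equation (4) and Propositions 9(c), 11 and 12 give
$$\chi(\chi+1)F(g,f)\sim\lambda\,\psi(x)\,\Omega^0(f,g).$$
By (2), $A+xp=(\chi+2)A/2g$. With (16) this gives
$$F(g,f)\sim\lambda\,\frac{A^2}{4g^2}\cdot\frac{\omega^0(f,g)}{4r\sinh^2(p/2)\,\Gamma^*(f)\,\Gamma^*(f/p)}.$$
Since $\Gamma(2g-\frac12)\sim4g^2\,\Gamma(2g-\frac52)$, this is the stated formula. $\square$

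**Proof of Corollary 2.** The formulas for $r$, $x$ and $b$ follow by solving (1) and $\mu=1$. Since $V'_0=0$, we have $\widetilde{zV'}=\big(s+\sqrt r(w+w^{-1})\big)\widetilde{V'}$, which vanishes at $p=p(x)$. Hence $\widetilde V=(\frac12-\frac1d)\widetilde{z^2}$, and Lemma 5(c) gives $A$. $\square$

**Proof of Corollary 3.** Let $x_f$ be the solution of (2). The function
$$f\mapsto-2g\log A(x_f)+f\log(x/x_f)$$
has derivative $\log(x/x_f)$ and second derivative $-1/\sigma^2$. It is therefore concave, with maximum $-2g\log A(x)$ where $x_f=x$.

Apart from $\Gamma(2g-\frac52)$, the remaining factors in Theorem 1 have a uniformly bounded product. This product varies by a factor $1+o(1)$ within distance $g^{2/3}$ of the maximum. By concavity, the other values of $f$ contribute negligibly. The allowed values of $f$ have spacing $\Delta/\kappa$, so the Gaussian sum contributes the factor $(\kappa/\Delta)\sqrt{2\pi\sigma^2}$. $\square$
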